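# Unconditional bases of $L^p$ and $H^1$ are determined by their $\ell^p$-subsequences

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

For $1<p<\infty$ let $H^p=L^p=L^p[0,1]$. Let $H^1$ be the dyadic Hardy space in any fixed finite number of parameters (see Section 4). Let $x=(x_n)$ be a normalized unconditional basic sequence in $H^p$. We call $x$ *complemented* if its closed span is complemented. This paper is about the family
$$\mathcal I(x)=\{S\subseteq\mathbb N:\ (x_n)_{n\in S}\text{ is equivalent to the unit vector basis of }\ell^p(S)\}.$$

For the Haar system and $p\ne2$, this is the family of collections of dyadic intervals that satisfy the Carleson packing condition. Müller [M] proved that a rearrangement of the Haar system acts isomorphically on BMO exactly when it preserves this condition in both directions. We show that the phenomenon does not depend on the dyadic structure: $\mathcal I(x)$ is a complete invariant for *all* unconditional bases of $L^p$ and $H^1$. We then determine which families occur in $L^p$, and show that the answer depends on $p$.

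A finite set $S$ is an *$M$-set* of $x$ if
$$M^{-1}\|a\|_p\le\Big\|\sum_{n\in S}a_nx_n\Big\|\le M\|a\|_p\quad\text{for all }a\in\ell^p(S).$$
Let $\mathcal K_M(x)$ be the convex hull of the indicator functions of the $M$-sets.

**Theorem 1.** *Let $1\le p<\infty$, $p\neq2$. Let $x,y$ be normalized unconditional basic sequences in $H^p$, both complemented if $p<2$. The following are equivalent.*

*(i) $x$ and $y$ are equivalent.*

*(ii) $\mathcal I(x)=\mathcal I(y)$.*

*More precisely, $\mathcal I(x)\subseteq\mathcal I(y)$ holds iff the map $x_n\mapsto y_n$ is bounded (for $p>2$), respectively the map $y_n\mapsto x_n$ is bounded (for $p<2$). For every sufficiently large $M$,*
$$\Big\|\sum a_nx_n\Big\|^p\approx\begin{cases}\inf_{\pi\in\mathcal K_M(x)}\sum|a_n|^p\pi_n^{1-p/2},&p>2,\\[4pt] \sup_{\pi\in\mathcal K_M(x)}\sum|a_n|^p\pi_n^{1-p/2},&p<2.\end{cases}\tag{1.1}$$

Here $(a_n)$ is finitely supported, terms with $a_n=0$ are omitted, and the constants do not depend on $(a_n)$.

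Let $\mathcal A=(A_n)$ be a sequence of subsets of $[0,1]$ of positive measure. The Carleson constant $[\![S]\!]_{\mathcal A}$ of $S\subseteq\mathbb N$ is the least $M$ such that
$$\sum_{n\in F}|A_n|\le M\Big|\bigcup_{n\in F}A_n\Big|\quad\text{for all finite }F\subseteq S.\tag{1.2}$$
Put $\mathcal I(\mathcal A)=\{S:[\![S]\!]_{\mathcal A}<\infty\}$ and $E_nh=1_{A_n}|A_n|^{-1}\int_{A_n}h$. We say that $\mathcal A$ satisfies *Stein's inequality in $L^p$* if
$$\Big\|\Big(\sum|E_nh_n|^2\Big)^{1/2}\Big\|_p\le C\Big\|\Big(\sum|h_n|^2\Big)^{1/2}\Big\|_p\quad\text{for all }h_n\in L^p.\tag{1.3}$$

**Theorem 2.** *Let $1<p<\infty$, $p\ne2$. For a family $\mathcal I$ of subsets of $\mathbb N$ the following are equivalent.*

*(i) $\mathcal I=\mathcal I(x)$ for a complemented normalized unconditional basic sequence $x$ in $L^p$.*

*(ii) $\mathcal I=\mathcal I(\mathcal A)$ for a sequence $\mathcal A$ that satisfies Stein's inequality in $L^p$.*

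*Every $x$ as in (i) is equivalent to $(b_n/\|b_n\|_p)$, where $(b_n)$ is a $\{-1,0,1\}$-valued block basis of the Haar system and the orthogonal projection onto its span is bounded on $L^p$.*

**Corollary.** *Let $p,q\in(1,\infty)\setminus\{2\}$. Suppose that each of two systems of functions is an unconditional basis of both $L^p$ and $L^q$. If the normalized systems are equivalent in $L^p$, then the normalized systems are equivalent in $L^q$.*

**Theorem 3.** *For each integer $d\ge3$ there is a family $\mathcal I_d$ such that, for $1\le p<\infty$, $p\ne2$, the following are equivalent.*

*(i) $H^p$ has a normalized unconditional basis $x$ with $\mathcal I(x)=\mathcal I_d$.*

*(ii) $\frac{2d}{d+1}\le p\le\frac{2d}{d-1}$.*

Theorem 1 assumes no relation between the supports of $x_n$ and $y_n$, and no uniformity of constants in (ii). Complementation cannot be dropped for $1<p<2$. Indeed $L^p$ contains $\ell^t$ for $p<t\le2$, and for each of these unit vector bases $\mathcal I$ consists of the finite sets.

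Several special cases of Theorem 1 were known. The case in which $p>2$ and $\mathcal I(x)$ consists of the finite sets goes back to Kadec and Pełczyński [KP]. For independent symmetric variables it follows from Rosenthal's inequality [R]. Rearrangements of the Haar system were treated by Semyonov [S] when they preserve lengths, and by Müller [M] in general. Geiss, Müller and Pillwein [GMP] proved that their boundedness extrapolates in $p$. For the Haar system, (1.1) is close to the factorization of tent spaces in [CV].

For general sequences the closest work is that of Alspach and Tong. They proved that every unconditional basic sequence in $L^p$, $p>2$, has an equivalent norm given by partitions and weights [AT2], and they asked which such norms define complemented subspaces [AT1]. Their data are not determined by the equivalence class of the basis. We know of no earlier classification by an invariant such as $\mathcal I(x)$.

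## 2. The Carleson constants

Fix $1<r<\infty$, let $s=r/(r-1)$, and write $\langle f,g\rangle=\int fg$. A *system with exponent $r$* is a sequence $\varphi=(\varphi_n)$ of nonnegative functions on $[0,1]$ with $\|\varphi_n\|_r=1$. For a nonnegative sequence $\pi$ put
$$[\![\pi]\!]_\varphi=\sup\Big\{\sum\pi_n\langle\varphi_n,w\rangle^s:\ w\ge0,\ \|w\|_s\le1\Big\},\qquad[\![S]\!]_\varphi=[\![1_S]\!]_\varphi .$$
This is the constant of a Carleson embedding. It is monotone, subadditive and positively homogeneous in $\pi$. Singletons have constant $1$, so $\sup\pi_n\le[\![\pi]\!]_\varphi$.

For $c_n\ge0$, duality and Hölder's inequality give
$$\Big\|\sum c_n\varphi_n\Big\|_r^r\le[\![\pi]\!]_\varphi^{\,r-1}\sum c_n^r\pi_n^{1-r}.\tag{2.1}$$
For $\pi=1_S$ the constant is the best possible, again by duality. The next lemma, a form of Schur's test, shows that every finite sum is computed by some $\pi$.

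**Lemma 1.** *Let $F$ be finite, $c_n>0$ for $n\in F$, and $G=\sum_Fc_n\varphi_n$. Put $\pi_n=c_n\langle\varphi_n,G^{r-1}\rangle^{1-s}$ on $F$ and $\pi_n=0$ elsewhere. Then $[\![\pi]\!]_\varphi\le1$ and $\sum_F c_n^r\pi_n^{1-r}=\|G\|_r^r$.*

*Proof.* Hölder's inequality for the measure $\varphi_n\,dt$ gives
$$\langle\varphi_n,w\rangle^s\le\langle\varphi_n,w^s/G\rangle\,\langle\varphi_n,G^{r-1}\rangle^{s-1}.$$
Hence $\sum\pi_n\langle\varphi_n,w\rangle^s\le\sum c_n\langle\varphi_n,w^s/G\rangle\le\int w^s$. Since $(r-1)(s-1)=1$, we have $c_n^r\pi_n^{1-r}=c_n\langle\varphi_n,G^{r-1}\rangle$. These numbers add up to $\int G^r$. ∎

Now let $x$ be a normalized unconditional basic sequence in $L^p$, $p>2$. Its *associated system* is $\varphi_n=|x_n|^2$, with $r=p/2$. Khintchine's inequality gives
$$\Big\|\sum a_nx_n\Big\|_p^p\approx\Big\|\sum|a_n|^2\varphi_n\Big\|_r^r\ge\sum|a_n|^p.\tag{2.2}$$
Thus $S\in\mathcal I(x)$ iff $[\![S]\!]_\varphi<\infty$.

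Let $m_x(S)$ be the least $M$ for which the finite set $S$ is an $M$-set of $x$. We say that two functions of finite sets *control each other* if they are bounded on the same families of sets. By (2.1) and (2.2), $m_x$ and $[\![\cdot]\!]_\varphi$ control each other.

We end this section with the model case of indicator functions. Let $(\varepsilon_n)$ be the Rademacher functions. Given $\mathcal A$, define
$$e_n=|A_n|^{-1/p}\,1_{A_n}\otimes\varepsilon_n\in L^p([0,1]^2)\cong L^p .$$
This is a normalized unconditional basic sequence, and
$$\Big\|\sum a_ne_n\Big\|_p\approx\Big\|\Big(\sum|a_n|^2|A_n|^{-2/p}1_{A_n}\Big)^{1/2}\Big\|_p.\tag{2.3}$$

**Lemma 2.** *Let $\mathcal A$ satisfy Stein's inequality in $L^p$, where $1<p<\infty$, $p\ne2$. Then $e$ is complemented, and $m_e$ and $[\![\cdot]\!]_{\mathcal A}$ control each other. In particular $\mathcal I(e)=\mathcal I(\mathcal A)$.*

*Proof.* To project onto the span of $e$, apply the Rademacher projection in the second variable, and then apply $E_n$ to the coefficient of $\varepsilon_n$. This map is bounded by Khintchine's inequality and (1.3).

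Let $S$ be finite with $[\![S]\!]_{\mathcal A}\le M$. There are pairwise disjoint sets $B_n\subseteq A_n$, $n\in S$, with $|B_n|=|A_n|/M$. This is the fractional marriage theorem, applied to the atoms of the algebra generated by these $A_n$; see also [D], [H]. We have $1_{B_n}\le1_{A_n}=ME_n1_{B_n}$. By (1.3), the right side of (2.3) lies between $M^{-1/p}\|a\|_p$ and $CM^{1-1/p}\|a\|_p$ when $a$ is supported in $S$.

Conversely let $F$ be a subset of an $M$-set. Put $N=\sum_F1_{A_n}$, $\lambda=\int N$ and $\nu=|\{N>0\}|$. Taking $a_n=|A_n|^{1/p}$ on $F$ gives $\int N^{p/2}\approx\lambda$, with constants depending on $M$. By Jensen's inequality, $\int N^{p/2}$ is at least $\nu(\lambda/\nu)^{p/2}$ if $p>2$, and at most this number if $p<2$. In both cases $\lambda/\nu$ is bounded. ∎

Stein's inequality passes from $L^p$ to $L^{p'}$ by duality, and to the exponents in between by interpolation. For $p>2$ it holds whenever the maximal operator $\mathcal Mw=\sup_nE_n|w|$ is bounded on $L^{(p/2)'}$, because
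$$\int\sum|E_nh_n|^2\,w\le\int\sum|h_n|^2\,\mathcal Mw\quad\text{for }w\ge0.\tag{2.4}$$
This applies to dyadic intervals and dyadic rectangles. By Paley's inequality and Lemma 2, the family $\mathcal I$ of the corresponding Haar system in $L^p$ consists of the Carleson collections.

## 3. Equivalence of bases in $L^p$

Müller's proof that Carleson preservation implies boundedness uses an argument of Jones [J], which splits a dyadic Carleson measure into Carleson collections one generation at a time. Our Main Lemma holds for an arbitrary system, where there are no generations. We select at random and then discard bad indices, a strategy familiar from [BT].

**Lemma 3 (Main Lemma).** *There is a constant $M_r$, depending only on $r$, with the following property. If $\pi$ is finitely supported and $[\![\pi]\!]_\varphi\le1$, then $\pi/2$ is a convex combination of indicators of finite sets $S$ with $[\![S]\!]_\varphi\le M_r$.*

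*Proof.* Let $F$ be the support of $\pi$. The sets $S\subseteq F$ with $[\![S]\!]_\varphi\le M_r$ form a hereditary family. By the separation theorem it therefore suffices to find, for given $b_n\ge0$, such a set $S$ with
$$\sum_{n\in S}b_n\ge\tfrac12\sum_{n\in F}\pi_nb_n.\tag{3.1}$$
Remove from $F$ the indices with $b_n=0$, and put $c_n=b_n^{1/r}$. Let $\delta_n$ be independent $\{0,1\}$-valued variables with means $\pi_n$, and let $G=\sum_F\delta_nc_n\varphi_n$.

Rosenthal's inequality [R] for independent nonnegative variables states that
$$\mathbb E\Big(\sum\xi_n\Big)^r\le C_r\Big[\Big(\sum\mathbb E\xi_n\Big)^r+\sum\mathbb E\xi_n^r\Big].$$
Apply it at each point of $[0,1]$, integrate, and use (2.1). This gives
$$\mathbb E\|G\|_r^r\le C_r\Big[\Big\|\sum\pi_nc_n\varphi_n\Big\|_r^r+\sum\pi_nc_n^r\Big]\le2C_r\sum\pi_nb_n.\tag{3.2}$$
Put $K=4C_r$ and
$$S=\{n\in F:\ \delta_n=1,\ \langle\varphi_n,G^{r-1}\rangle\le Kc_n^{r-1}\}.$$
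On $S$, the weights that Lemma 1 assigns to $G$ are at least $c_n(Kc_n^{r-1})^{1-s}=K^{1-s}$. Hence $[\![S]\!]_\varphi\le K^{s-1}=:M_r$ for every outcome.

If $\delta_n=1$ and $n\notin S$, then $b_n\le K^{-1}c_n\langle\varphi_n,G^{r-1}\rangle$. Therefore
$$\sum_Sb_n\ge\sum_F\delta_nb_n-K^{-1}\|G\|_r^r .$$
By (3.2) the expectation of the right side is at least $\frac12\sum\pi_nb_n$. So (3.1) holds for some outcome. ∎

Let $\mathcal K_M(\varphi)$ be the convex hull of the indicators of finite sets with $[\![S]\!]_\varphi\le M$.

**Proposition 1.** *For $M\ge M_r$ and finitely supported $c_n\ge0$,*
$$2^{1-r}\inf_{\pi\in\mathcal K_M(\varphi)}\sum c_n^r\pi_n^{1-r}\le\Big\|\sum c_n\varphi_n\Big\|_r^r\le M^{r-1}\inf_{\pi\in\mathcal K_M(\varphi)}\sum c_n^r\pi_n^{1-r}.$$

*Proof.* Every $\pi\in\mathcal K_M(\varphi)$ has $[\![\pi]\!]_\varphi\le M$, so (2.1) gives the upper estimate. For the lower estimate take $\pi$ from Lemma 1. By Lemma 3, $\pi/2\in\mathcal K_M(\varphi)$. ∎

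The next lemma supplies the uniformity that Theorem 1 does not assume.

**Lemma 4.** *Let $\varphi$ and $\psi$ be systems, possibly with different exponents. Suppose that $[\![S]\!]_\varphi<\infty$ implies $[\![S]\!]_\psi<\infty$. Then for each $M$ there is $M'$ such that $[\![S]\!]_\varphi\le M$ implies $[\![S]\!]_\psi\le M'$.*

*Proof.* Let $r,s$ refer to $\varphi$, and put $\alpha_n=\langle\varphi_n,1\rangle^s$. Suppose the conclusion fails for $M$. Then there are finite sets $F$ with $[\![F]\!]_\varphi\le M$ and $[\![F]\!]_\psi$ arbitrarily large.

Such a set has $\sum_F\alpha_n\le M$. For $\eta>0$ it splits into at most $M/\eta$ singletons with $\alpha_n>\eta$, and at most $1+M/\eta$ sets on each of which $\sum\alpha_n\le2\eta$. By subadditivity of $[\![\cdot]\!]_\psi$, we may therefore require in addition that $\sum_F\alpha_n$ be as small as we please.

Let $t_1=1$. Given $t_j$, choose a finite set $F_j$ with
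$$[\![F_j]\!]_\varphi\le M,\qquad[\![F_j]\!]_\psi\ge j,\qquad t_j^s\sum_{F_j}\alpha_n\le2^{-j}.$$
Then choose $t_{j+1}>t_j$ so that $\sum_{F_j}\|\varphi_n1_B\|_r^s\le2^{-j}$ whenever $|B|\le t_{j+1}^{-s}$.

Let $w\ge0$ and $\|w\|_s\le1$. Split $w$ according to the sets $\{w\le t_j\}$, $\{t_j<w\le t_{j+1}\}$ and $\{w>t_{j+1}\}$. The last has measure at most $t_{j+1}^{-s}$. Hence
$$\sum_{n\in F_j}\langle\varphi_n,w\rangle^s\le3^s\Big(2^{1-j}+M\int_{\{t_j<w\le t_{j+1}\}}w^s\Big).$$
Summing over $j$ shows that $S=\bigcup F_j$ has $[\![S]\!]_\varphi\le3^s(2+M)$. But $[\![S]\!]_\psi=\infty$, a contradiction. ∎

*Proof of Theorem 1 for $p>1$.* First let $p>2$, and let $\varphi,\psi$ be associated with $x,y$. Since $m_x$ and $[\![\cdot]\!]_\varphi$ control each other, for large $M$ there is $M_1$ with
$$\mathcal K_{M_r}(\varphi)\subseteq\mathcal K_M(x)\subseteq\mathcal K_{M_1}(\varphi).$$
Thus (1.1) follows from Proposition 1 and (2.2).

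If $\mathcal I(x)\subseteq\mathcal I(y)$, Lemma 4 gives $\mathcal K_{M_r}(\varphi)\subseteq\mathcal K_{M'}(\psi)$ for some $M'\ge M_r$. Proposition 1 then gives
$$\Big\|\sum c_n\psi_n\Big\|_r^r\le(2M')^{r-1}\Big\|\sum c_n\varphi_n\Big\|_r^r.\tag{3.3}$$
So $x_n\mapsto y_n$ is bounded. Conversely, such a bounded map transfers upper $\ell^p$-estimates from $x$ to $y$, and lower ones always hold by (2.2).

Now let $1<p<2$. Composing the coefficient functionals of $x$ with a projection onto its span gives a sequence $x^*$ in $L^{p'}$ that is equivalent to the dual basis. We normalize it, which does not change its equivalence class. By duality $m_x$ and $m_{x^*}$ control each other, so $\mathcal I(x)=\mathcal I(x^*)$. Also $y_n\mapsto x_n$ is bounded iff $x_n^*\mapsto y_n^*$ is bounded.

Finally, by the first case, $\|\sum b_nx_n^*\|\approx\inf_\pi\|b\pi^{1/2-1/p}\|_{p'}$, where $\pi$ runs over $\mathcal K_M(x)$ and $M$ is large. The dual norm is $\sup_\pi\|a\pi^{1/p-1/2}\|_p$. This is (1.1). ∎

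**Remark.** By (3.3), the inclusion $\mathcal I(x)\subseteq\mathcal I(y)$ improves itself to the linear estimate $[\![S]\!]_\psi\le2M'[\![S]\!]_\varphi$. This is the form of the condition in [M].

## 4. Equivalence of bases in $H^1$

We reduce $p=1$ to $1<p<2$ by interpolating the basis with $\ell^2$.

Let $R$ run over the dyadic rectangles in $[0,1]^k$. For a sequence $h=(h_R)$ put
$$\mathbb S(h)=\Big(\sum|h_R|^2\,1_R/|R|\Big)^{1/2}.$$
Through the $L^2$-normalized Haar coefficients, $H^1$ is the lattice of sequences with norm $\|\mathbb S(h)\|_1$. The pairing is $\langle h,g\rangle=\sum h_Rg_R$.

The *coefficient lattice* $X$ of an unconditional basic sequence $x$ consists of the finitely supported sequences, with $\|a\|_X=\sup_{|\theta_n|\le1}\|\sum\theta_na_nx_n\|$. The following diagonal argument is standard; compare [KW].

**Lemma 5.** *Let $Z$ be the sequence lattice $H^1$ or the function lattice $L^p$, $1<p<\infty$. Let $x$ be complemented in $Z$. There are nonnegative $f_n\in Z$ and $g_n\in Z^*$ with $\langle f_n,g_n\rangle=1$ and*
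$$\Big\|\Big(\sum|a_nf_n|^2\Big)^{1/2}\Big\|_Z\le C\|a\|_X,\qquad\big\|(\langle|h_n|,g_n\rangle)_n\big\|_X\le C\Big\|\Big(\sum|h_n|^2\Big)^{1/2}\Big\|_Z.\tag{4.1}$$

*Proof.* Khintchine's inequality, with Hilbert space coefficients in the case of $H^1$, gives
$$\mathbb E\Big\|\sum\varepsilon_nh_n\Big\|_Z\approx\Big\|\Big(\sum|h_n|^2\Big)^{1/2}\Big\|_Z .$$
This proves the first estimate with $f_n=|x_n|$.

Let $P=\sum x_n^*\otimes x_n$ be a bounded projection, and let $D_\varepsilon x_n=\varepsilon_nx_n$. Then
$$\sum x_n^*(h_n)x_n=\mathbb E\,D_\varepsilon P\Big(\sum\varepsilon_nh_n\Big).$$
Multiplying $h_n$ by a unimodular function, we may assume that $x_n^*(h_n)=\langle|h_n|,|x_n^*|\rangle$. So the second estimate holds with $g_n=|x_n^*|/\langle|x_n|,|x_n^*|\rangle$, the denominator being at least $1$. ∎

Fix $1<p<2$ and define $\theta$ by $1/p=1-\theta/2$. For a normed sequence lattice $X$, let $X_p$ be the Calderón product $X^{1-\theta}(\ell^2)^\theta$. Its unit ball consists of the sequences $a$ such that
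$$|a|\le b^{1-\theta}u^{\theta/2},\quad\text{that is,}\quad|a|^p\le b^{2-p}u^{p-1},\tag{4.2}$$
for some $b,u\ge0$ with $\|b\|_X\le1$ and $\sum u_n\le1$. Note that $(\ell^1)_p=\ell^p$. The next two lemmas are versions of results in [CNS] and [FJ], respectively.

**Lemma 6.** *For lattice norms on finitely supported sequences, $\|\cdot\|_Y\le C\|\cdot\|_X$ for some $C$ iff $\|\cdot\|_{Y_p}\le C'\|\cdot\|_{X_p}$ for some $C'$. Each constant is bounded in terms of the other and $p$.*

*Proof.* The forward implication is clear. For the converse let $b,v\ge0$ lie in the unit balls of $X$ and $Y^*$. Suppose $\lambda=\sum b_nv_n>0$, and put $u=bv/\lambda$. By hypothesis
$$b^{2-p}u^{p-1}\le C'^p\,b'^{\,2-p}u'^{\,p-1}$$
for some $b',u'\ge0$ with $\|b'\|_Y\le1$ and $\sum u_n'\le1$. Multiply by $v^{2-p}$ and sum. Hölder's inequality gives $\lambda^{2-p}\le C'^p$. ∎

**Lemma 7.** *The norm of $a$ in $(H^1)_p$ is equivalent to $\|\mathbb S(a)\|_p$.*

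*Proof.* If (4.2) holds, then $\mathbb S(a)\le\mathbb S(b)^{1-\theta}\,\mathbb S(\sqrt u)^\theta$, and hence $\|\mathbb S(a)\|_p\le1$.

Conversely let $\|\mathbb S(a)\|_p=1$ and $\Omega_j=\{\mathbb S(a)>2^j\}$. For $a_R\ne0$ let $j(R)$ be the largest $j$ with $|R\cap\Omega_j|>|R|/2$. By the strong maximal theorem, the union $\tilde\Omega_j$ of the rectangles with $j(R)=j$ has measure at most $C|\Omega_j|$. Thus
$$\sum_{j(R)=j}|a_R|^2\le2\int_{\tilde\Omega_j\setminus\Omega_{j+1}}\mathbb S(a)^2\le C4^j|\Omega_j|.$$
Put $b_R=2^{(p-1)j(R)}|a_R|$ and $u_R=2^{(p-2)j(R)}|a_R|^2$. Then $|a|^p=b^{2-p}u^{p-1}$. Both $\sum u_R$ and, by Cauchy–Schwarz on each $\tilde\Omega_j$, $\|\mathbb S(b)\|_1$ are at most $C\sum2^{jp}|\Omega_j|\le C$. ∎

**Proposition 2.** *Let $x$ be complemented in $H^1$ and let $1<p<2$. The unit vectors of $X_p$ are equivalent to a complemented normalized unconditional basic sequence $x'$ in $L^p$. Moreover $m_x$ and $m_{x'}$ control each other, so $\mathcal I(x')=\mathcal I(x)$.*

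*Proof.* Let $Z=H^1$ and take $f_n,g_n$ from Lemma 5. Each $\mu_n=f_ng_n$ is a probability sequence on the rectangles. Put
$$f_n'=f_n^{1-\theta}\mu_n^{\theta/2},\qquad g_n'=g_n^{1-\theta}\mu_n^{\theta/2}.$$
Then $\langle f_n',g_n'\rangle=1$. We check (4.1) for $X_p,Z_p,f_n',g_n'$.

If $a$ satisfies (4.2), then
$$\Big(\sum|a_nf_n'|^2\Big)^{1/2}\le\Big(\sum b_n^2f_n^2\Big)^{(1-\theta)/2}\Big(\sum u_n\mu_n\Big)^{\theta/2}.$$
This gives the first estimate.

For the second, let $H=(\sum|h_n|^2)^{1/2}\le B^{1-\theta}U^{\theta/2}$, where $\|B\|_Z\le1$ and $\sum_RU_R\le1$. Write $|h_n|=\lambda_nH$ with $\sum_n\lambda_{n,R}^2\le1$ for each $R$. By the Hölder and Cauchy–Schwarz inequalities,
$$\langle|h_n|,g_n'\rangle\le\langle\lambda_nB,g_n\rangle^{1-\theta}\Big(\sum_R\lambda_{n,R}^2U_R\Big)^{\theta/2}.$$
By (4.1), the sequence $(\langle\lambda_nB,g_n\rangle)_n$ has norm at most $C$ in $X$. The sums over $R$ add up to at most $1$. This gives the second estimate.

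Hence $a\mapsto(a_nf_n')$ maps $X_p$ boundedly into $Z_p(\ell^2)$, with the bounded left inverse $(h_n)\mapsto(\langle h_n,g_n'\rangle)$. By Lemma 7 and the inequalities of Paley and Khintchine, $Z_p(\ell^2)$ is isomorphic to the span in $L^p([0,1]^{k+1})$ of the products of Haar functions with Rademacher functions. That span is complemented.

The last assertion follows from Lemma 6, applied to $\ell^1(S)$ and the restriction of $X$ to $S$. ∎

*Proof of Theorem 1 for $H^1$.* Fix an auxiliary $p\in(1,2)$, and take $x',y'$ from Proposition 2. By Section 3, $\mathcal I(x)\subseteq\mathcal I(y)$ iff $y_n'\mapsto x_n'$ is bounded. By Lemma 6 this holds iff $y_n\mapsto x_n$ is bounded.

For (1.1), let $M$ be large and let $N$ be the lattice with norm $\|a\|_N=\sup_{\pi\in\mathcal K_M(x)}\sum|a_n|\pi_n^{1/2}$. Formula (1.1) for $x'$ gives
$$\|a\|_{X_p}^p\approx\sup_{\pi\in\mathcal K_M(x)}\sum|a_n|^p\pi_n^{1-p/2}.\tag{4.3}$$
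If $|a|^p=b^{2-p}u^{p-1}$, the sum in (4.3) equals $\sum(b_n\pi_n^{1/2})^{2-p}u_n^{p-1}$. By Hölder's inequality, $\|\cdot\|_{X_p}\le C\|\cdot\|_{N_p}$. Lemma 6 yields $\|\cdot\|_X\le C\|\cdot\|_N$.

Conversely let $b\ge0$, $\|b\|_X\le1$, $\pi\in\mathcal K_M(x)$ and $\lambda=\sum b_n\pi_n^{1/2}>0$. Take $u=b\pi^{1/2}/\lambda$. The corresponding $a$ has $\|a\|_{X_p}\le1$, and the sum in (4.3) equals $\lambda^{2-p}$. So $\lambda\le C$. ∎

**Remarks.** 1) Let $\tau$ be an injective map of the dyadic rectangles. Apply Theorem 1 to the normalized Haar basis of $H^1$ and its rearrangement by $\tau$, and dualize. The rearrangement of the $L^\infty$-normalized Haar system is bounded on dyadic product BMO iff $\tau$ maps Carleson collections, in the sense of (1.2), to Carleson collections. For $k=1$ this recovers the Carleson criterion of [M].

2) An unconditional basis of VMO is shrinking, since the dual $H^1$ is separable. Hence two normalized unconditional bases of VMO are equivalent iff they have the same $c_0$-subsequences.

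3) Theorem 1 is invariant under isomorphisms. By Maurey's theorem [Ma] it also holds for the Hardy space $H^1$ of the disc.

## 5. Reduction to indicator functions

We now show that the model of Lemma 2 is the general complemented case. The reason is that a rank one projection bounded for two different exponents has a substantial flat part.

**Lemma 8.** *Let $p,q\in(1,\infty)$ be distinct. Let $f_n,g_n\ge0$, $\langle f_n,g_n\rangle=1$ and $T_nh=\langle h,g_n\rangle f_n$. Suppose that $(h_n)\mapsto(T_nh_n)$ is bounded on $L^t(\ell^2)$ for $t=p,q$. Then there is a sequence $\mathcal A$ which, for $t=p,q$, satisfies Stein's inequality in $L^t$ and*
$$\Big\|\Big(\sum|a_n|^2f_n^2/\|f_n\|_t^2\Big)^{1/2}\Big\|_t\approx\Big\|\Big(\sum|a_n|^2|A_n|^{-2/t}1_{A_n}\Big)^{1/2}\Big\|_t.\tag{5.1}$$

*Proof.* Fix $n$ and drop the index; all constants will be independent of $n$. We have $\|f\|_t\|g\|_{t'}\le K$ for $t=p,q$. Let $\mu$ be the probability measure with density $fg$. On $\{fg>0\}$ put $\rho_t=f^{t-1}/(\|f\|_t^t\,g)$. Then
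$$\int\rho_t\,d\mu\le1,\qquad\int\rho_t^{1-t'}d\mu\le\|f\|_t^{t'}\|g\|_{t'}^{t'}\le K^{t'}.$$
By Chebyshev's inequality there are a constant $\Lambda$ and a set $A$ with $\mu(A)\ge1/2$ on which $\rho_p,\rho_q\in[\Lambda^{-1},\Lambda]$.

Now $\rho_p/\rho_q$ is a constant multiple of $f^{p-q}$, and $g$ is a constant multiple of $f^{p-1}/\rho_p$. So there are $\alpha,\beta>0$ with $\alpha\le f\le C\alpha$ and $\beta\le g\le C\beta$ on $A$. It follows that $\alpha\beta|A|\ge\delta:=1/(2C^2)$. Restoring the index, we obtain
$$|E_nh|\le\delta^{-1}T_n|h|,\qquad\alpha_n1_{A_n}\le f_n\le\delta^{-1}T_n(\alpha_n1_{A_n}).$$
The first relation gives Stein's inequality. The second shows that $(\sum|a_nf_n|^2)^{1/2}$ and $(\sum|a_n\alpha_n|^21_{A_n})^{1/2}$ have comparable $L^t$-norms. In particular $\|f_n\|_t\approx\alpha_n|A_n|^{1/t}$, and (5.1) follows. ∎

To produce a second exponent we change the density, as Johnson and Jones [JJ] do for a single operator. We use the following theorem of Rubio de Francia [GR, Section VI.5].

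*Let $p>2$ and $s=(p/2)'$. Suppose that linear operators $T_n$ satisfy*
$$\Big\|\Big(\sum_j|T_{n_j}h_j|^2\Big)^{1/2}\Big\|_p\le K\Big\|\Big(\sum_j|h_j|^2\Big)^{1/2}\Big\|_p\tag{5.2}$$
*for all finite choices of $n_j$ and $h_j$. Then for each $0\le v\in L^s$ there is $0\le v'\in L^s$ with $\|v'\|_s\le\|v\|_s$ and $\int|T_nh|^2v\le K^2\int|h|^2v'$ for all $n$ and $h$.*

*Proof of Theorem 2.* (ii) ⇒ (i): This is Lemma 2.

(i) ⇒ (ii): Both conditions are self-dual, so let $p>2$. Take $f_n=|x_n|$ and $g_n$ from Lemma 5, and define $T_n$ as in Lemma 8. By (4.1), inequality (5.2) holds for distinct $n_j$. It also holds with repetitions, because positivity gives
$$\Big(\sum_j|T_nh_j|^2\Big)^{1/2}\le T_n\Big(\sum_j|h_j|^2\Big)^{1/2}.$$

Put $v_0=1$ and $v_{j+1}=v_j'$. Let $w$ be the multiple of $\sum2^{-j}v_j$ with $\int w^s=1$. Then $\int|T_nh|^2w\le2K^2\int|h|^2w$.

Let $d\nu=w^s\,dt$. Since $s(1-2/p)=1$, multiplication by $w^{-s/p}$ maps $L^p$ isometrically onto $L^p(\nu)$, and $L^2(w)$ isometrically onto $L^2(\nu)$. It replaces $f_n,g_n$ by $f_nw^{-s/p},g_nw^{-s/p'}$. Identify $\nu$ with Lebesgue measure through its distribution function. Lemma 8 now applies with $q=2$. By (5.1), $x$ is equivalent to $e$, and Lemma 2 gives $\mathcal I(x)=\mathcal I(\mathcal A)$.

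For the last assertion let $p\neq2$ be arbitrary, and take $\mathcal A$ as in (ii). By Theorem 1 and Lemma 2, $x$ is equivalent to $e$. Replace $A_n$ by a finite union of dyadic intervals, so close that $E_n$ and $|A_n|^{-1/p}1_{A_n}$ each change by at most $2^{-n-1}$ in norm. This preserves (1.3). It changes the right side of (2.3) by at most $\frac12\sup|a_n|$, so it also preserves the equivalence class of $e$.

Choose $k_1<k_2<\dots$ so that $A_n$ is a union of dyadic intervals of length $2^{-k_n}$. Let $\sigma_n$ be the sum of all $L^\infty$-normalized Haar functions of this generation, and put $b_n=1_{A_n}\sigma_n$. By Paley's inequality, $(b_n/\|b_n\|_p)$ is equivalent to $e$. If $\Delta_nh$ is the part of the Haar expansion of $h$ in generation $k_n$, the orthogonal projection is
$$h\mapsto\sum\sigma_nE_n(\sigma_n\Delta_nh).$$
It is bounded on $L^p$ by (1.3) and Paley's inequality. ∎

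*Proof of the Corollary.* Let $p\ne q$, and let $(z_n)$ be an unconditional basis of $L^p$ and $L^q$. Its coefficient functionals are the same in both spaces. So the proof of Lemma 5 yields the same operators $T_n$ for both exponents. By Lemmas 8 and 2, both normalizations of $(z_n)$ have the family $\mathcal I(\mathcal A)$ for one sequence $\mathcal A$. Now apply Theorem 1. ∎

## 6. Examples

The families of Theorem 3 come from lines over finite fields. Fix $d\ge3$. For each prime $q$ choose an interval $J_q\subset[0,1]$, with these intervals pairwise disjoint. Divide $J_q$ into $q^d$ equal parts, labelled by the points of $\mathbb F_q^d$. For an affine line $\ell$, let $A_\ell$ be the union of the parts labelled by its points. Let $\mathcal A$ consist of all $A_\ell$, for all $q$.

Ellenberg, Oberlin and Tao [EOT, Section 4] proved the Nikodym maximal inequality
$$\sum_{z\in\mathbb F_q^d}\Big(\sup_{\ell\ni z}\frac1q\sum_{z'\in\ell}|f(z')|\Big)^d\le C_d\sum_{z\in\mathbb F_q^d}|f(z)|^d,$$
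with $C_d$ independent of $q$. So the maximal operator of $\mathcal A$ is bounded on $L^d$. Put $p_d=2d/(d-1)$. Then $(p_d/2)'=d$ and $p_d'=2d/(d+1)$. By (2.4), $\mathcal A$ satisfies Stein's inequality for $p_d'\le p\le p_d$. We show that no other choice of functions realizes the same family for a larger exponent.

**Proposition 3.** *Let $p>2$, and let $y=(y_\ell)$ be a normalized unconditional basic sequence in $L^p$ with $\mathcal I(y)=\mathcal I(\mathcal A)$. Then $p\le p_d$.*

*Proof.* Let $\varphi_\ell=|y_\ell|^2$ and $r=p/2$. Apply Lemma 4 in both directions to $\varphi$ and the system associated with $e$ in $L^{p_d}$. By Lemma 2, $[\![\cdot]\!]_\varphi$ and $[\![\cdot]\!]_{\mathcal A}$ control each other. All constants below are independent of $q$.

Fix $q$. Let $\Pi$ run over the affine planes, and $z$ over the points of the projective completion of $\mathbb F_q^d$. Each line then has $q+1$ points, and two distinct coplanar lines meet in exactly one point. Let $L$ be the number of lines. Each line lies in $m\approx q^{d-2}$ planes, and each plane contains $q^2+q$ lines. Put
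$$V_z=\sum_{\ell\ni z}\varphi_\ell,\qquad V_\Pi=\sum_{\ell\subset\Pi}\varphi_\ell .$$

The lines through $z$ are disjoint apart from $z$, so they satisfy (1.2) with $M=2$. By (2.1), $\|V_z\|_r^r$ is at most $C$ times their number. Hence
$$\sum_z\|V_z\|_r^r\le CLq.\tag{6.1}$$

A set with $[\![S]\!]_\varphi\le M_r$ satisfies (1.2) with a fixed constant, so it contains at most $Cq$ lines of any plane. Thus $\sum_{\ell\subset\Pi}\pi_\ell\le Cq$ for $\pi\in\mathcal K_{M_r}(\varphi)$. Proposition 1 and Jensen's inequality give $\|V_\Pi\|_r^r\ge c\,q^{2r}q^{1-r}$. There are $Lm/(q^2+q)$ planes, so
$$\sum_\Pi\|V_\Pi\|_r^r\ge cLm\,q^{r-1}.\tag{6.2}$$

We compare the two sums pointwise. For $\ell\subset\Pi$ write $V_\Pi=\varphi_\ell+W_{\ell,\Pi}$. Since two distinct lines lie in at most one plane,
$$\sum_{\Pi\supset\ell}W_{\ell,\Pi}\le\sum_{z\in\ell}V_z .$$
The left sum has $m$ terms and the right sum has $q+1$ terms. Concavity or convexity of $t^{r-1}$ therefore gives
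$$\sum_{\Pi\supset\ell}W_{\ell,\Pi}^{r-1}\le\gamma\sum_{z\in\ell}V_z^{r-1},\qquad\gamma=\begin{cases}m^{2-r},&r\le2,\\(q+1)^{r-2},&r\ge2.\end{cases}$$
Consequently
$$\sum_\Pi V_\Pi^r=\sum_\ell\varphi_\ell\sum_{\Pi\supset\ell}V_\Pi^{r-1}\le2^r\Big(m\sum_\ell\varphi_\ell^r+\gamma\sum_zV_z^r\Big).$$
Integrate, and use (6.1) and (6.2). We obtain
$$q^{r-1}\le C(1+\gamma q/m).\tag{6.3}$$

Let $q\to\infty$. If $r\ge2$, then $\gamma q/m\approx q^{r-1-(d-2)}$, which contradicts (6.3) because $d\ge3$. So $r<2$ and $\gamma q/m\approx q^{1-(d-2)(r-1)}$. Now (6.3) forces $(d-1)(r-1)\le1$, that is, $p\le p_d$. ∎

*Proof of Theorem 3.* Take as index set the disjoint union of the set of all lines and the index set of the Haar basis. Let $\mathcal I_d$ consist of the sets whose lines belong to $\mathcal I(\mathcal A)$ and whose dyadic intervals form a Carleson collection.

(ii) ⇒ (i): By Lemma 2 the span $X$ of $e$ is complemented in $L^p$, and $\mathcal I(e)=\mathcal I(\mathcal A)$. The sequence $e$ together with the normalized Haar basis is an unconditional basis of $X\oplus L^p$ with family $\mathcal I_d$. Since $L^p\cong\ell^p(L^p)$, Pełczyński's decomposition method gives $X\oplus L^p\cong L^p$.

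(i) ⇒ (ii): The subsequence indexed by the lines is complemented and has family $\mathcal I(\mathcal A)$. If $p>2$, Proposition 3 gives $p\le p_d$. If $1<p<2$, apply it to the dual sequence to get $p\ge p_d'$. If $p=1$, Proposition 2 would realize $\mathcal I(\mathcal A)$ by a complemented sequence for every exponent in $(1,2)$, which we have just excluded. ∎

**Remarks.** 1) By the proof of the Corollary, the basis obtained in $L^{p_d}$ is not equivalent to any normalized unconditional basis of $L^{p_d}$ that is also an unconditional basis of $L^t$ for some $t>p_d$.

2) Two questions remain open here. We do not know whether every $p>2$ is the exact endpoint for some family. Nor do we have an analogue of Theorem 2 for $H^1$; Proposition 2 gives only a necessary condition.
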